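\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cU{{\mathcal U}}
\def\cW{{\mathcal W}}
\def\e{\varepsilon}
\def\ga{\gamma}
\def\la{\lambda}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\title{A generic instability property of Lagrangian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for a generic time-periodic Lagrangian, a cohomology class
can obstruct Arnold diffusion only if the cross-sections of its Aubry set
remain connected in all finite covers. No resonance, hyperbolicity or
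closeness to an integrable system is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected manifold and $\T=\R/\Z$.
A $C^2$ function $L:\T\times TM\to\R$ is a \emph{Tonelli Lagrangian} if
\begin{itemize}
\item its Hessian along the fibers is positive definite,
\item it grows superlinearly along the fibers,
\item its Euler--Lagrange flow is complete.
\end{itemize}
As in \cite{BC}, we call $L$ \emph{strong Tonelli} when all the Lagrangians
$L-V$, $V\in C^\infty(\T\times M)$, are Tonelli. A property is
\emph{generic in the sense of Ma\~n\'e} \cite{Mane} if, given any strong
Tonelli $L$, it holds for $L-V$ for a residual set of potentials $V$ in the
$C^\infty$ topology.

Mather's theory \cite{Mat91,Mat93} attaches to each class $c\in H^1(M,\R)$ a
compact invariant set, the Aubry set. It projects homeomorphically onto a
subset $\cA(c)$ of $\T\times M$. Orbits travelling between these sets are
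described by Bernard's forcing relation \cite{B}. Choose closed forms $\la_c$
of class $c$, depending linearly on $c$. A \emph{pseudograph} of class $c$ is
a set
$$
\cG(c,w)=\{\la_c(x)+dw(x)\;:\;w\text{ is differentiable at }x\}\subset T^*M,
$$
where $w$ is semiconcave. Let $\varphi$ be the time-one map of the Hamiltonian
flow. The class $c$ \emph{forces} $c'$ if there is an $N$ such that, for each
pseudograph $\cG$ of class $c$, the set $\bigcup_{n=1}^N\varphi^n(\cG)$
contains the closure of a pseudograph of class $c'$. This relation is
transitive.

When $M$ is a circle, the theory of Birkhoff and Mather says that a class
forces its neighbors unless it carries an invariant circle. Our aim is a
criterion of the same kind, involving only the topology of $\cA(c)$, in every
dimension.

Let $M'$ be a connected finite cover of $M$, and let $\hat Y$ be a connected
infinite cyclic cover of $\T\times M'$. Choose a generator $\tau$ of its deck
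group and a continuous \emph{height} $\chi:\hat Y\to\R$ with
$\chi\circ\tau=\chi+1$. We say that $\hat Y$ is \emph{transverse} to $\cA(c)$
if $\chi\to+\infty$ along every lift of every orbit of $\cA(c)$. We say that
$\cA(c)$ is \emph{solid} if its preimage in every transverse cover is
connected.

The cover $\R\times M'$ is always transverse. So the slice $t=0$ of a solid set
is a continuum whose preimage in every $M'$ is connected. Invariant Lagrangian
graphs filled by the Aubry set are solid, and when $M$ is a circle there are no
other solid sets.

\begin{Thm}\label{main}
The following property is generic in the sense of Ma\~n\'e:

Every class $c\in H^1(M,\R)$ such that $\cA(c)$ is not solid has a
neighborhood whose elements all force each other.
\end{Thm}

Two sufficient conditions for forcing are proved in \cite{B}. The first, which
goes back to Mather \cite{Mat93}, moves $c$ only in the directions of the
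closed forms vanishing near the Ma\~n\'e set. The second is a variational form
of Arnold's mechanism. It requires several static classes, possibly after
passing to a finite cover as in \cite{Fathi,CP}, and isolated minimizing
connections between them. Bernard and Contreras \cite{BC} showed that,
generically, there are finitely many static classes for all $c$ at once.
Generic isolation of the connections was obtained by Cheng and Yan \cite{CY}
for Aubry sets lying in a two-dimensional invariant cylinder. Reduction to such
cylinders underlies the variational proofs of diffusion near integrable
systems \cite{BKZ,KZ,CX}; see \cite{Gu} for the analytic case.

Theorem \ref{main} needs no cylinder. It also applies when $\cA(c)$ has a
single static class in every finite cover, so that there is no globally
minimizing connection at all. Typical shapes are the product of an
Aubry--Mather Cantor set and a KAM circle with independent frequencies, or a
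filling lamination of a surface. In this case we produce \emph{locally}
minimizing homoclinic orbits, by an argument of symbolic dynamics.

\begin{Cor}\label{orbits}
The following property is generic in the sense of Ma\~n\'e.

\emph{(i)} If $C$ is a connected set of classes with non-solid Aubry sets,
then any two of these Aubry sets are joined by a heteroclinic orbit. Moreover,
some orbit visits in turn arbitrary neighborhoods of the Mather sets of any
sequence of classes of $C$.

\emph{(ii)} If some path tending to infinity in $H^1(M,\R)$ consists of classes
with non-solid Aubry sets, then there is an orbit whose speed tends to
infinity.
\end{Cor}

Mather conjectured \cite[\S13]{Mat93} that an orbit as in (ii) exists
generically when $\dim M\ge2$. This is known for certain geodesic flows
perturbed by a potential \cite{BT,DLS,GT}. Du \cite{Du} proved a version for
twist maps in the $C^{1,\alpha}$ topology. Solidity can sometimes be excluded
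by the fundamental group alone.

\begin{Cor}\label{groups}
Let $G$ be the free group $F_2$, or a group $\Z^2\rtimes_\Lambda\Z$ with
$\Lambda\in SL_2(\Z)$ hyperbolic. Assume that some nonzero homomorphism
$e:\pi_1(M)\to\Z$, restricted to a subgroup of finite index, factors through an
epimorphism onto $G$. Then Mather's conjecture holds on $M$.
\end{Cor}

This covers the surfaces of negative Euler characteristic, the torus bundles
over the circle with hyperbolic monodromy, and the products of these with any
closed manifold.

We do not prove Mather's conjecture on tori. There, Corollary \ref{orbits} says
only that a generic Lagrangian without escaping orbits has solid Aubry sets on
every path to infinity. Nor do we prove that Lagrangian graphs are the only
obstructions, since a solid set need not be a graph over all of $M$.

\section{Abstract results}

Assume that we are given
\begin{itemize}
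\item a set $\cC$ and a function $a:\cC\to\R$ which is bounded below,
\item finitely many functions $o_s:\cC\to[0,\infty)$, $s\in J$,
\item positive numbers $\e,\eta,\kappa$.
\end{itemize}
For $\xi\in[0,\e]^J$ put $a_\xi=a+\sum_s\xi_so_s$. An \emph{$\eta$-minimizer} is
an element $\ga$ with $a_\xi(\ga)\le\inf a_\xi+\eta$. A \emph{staircase} of
length $N$ consists of $\eta$-minimizers $\ga_1,\dots,\ga_N$ and indices
$s_1,\dots,s_N$ such that
$$
o_{s_j}(\ga_j)\ge\kappa,\qquad o_{s_i}(\ga_j)=0\quad\text{for } i>j.
$$
The next statement adapts the isolation lemma of Mulmuley, Vazirani and
Vazirani \cite{MVV}.

\begin{Thm}\label{isolation}
If $\xi$ is uniformly distributed in $[0,\e]^J$, then a staircase of length $N$
exists with probability at most $|J|^N(2\eta/\kappa\e)^{N-1}$.
\end{Thm}

\begin{proof}
The indices of a staircase are distinct. Fix them, and let $m_j(\xi)$ be the
infimum of $a_\xi$ on the set
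$$
\{o_{s_j}\ge\kappa\}\cap\{o_{s_i}=0\text{ for }i>j\},
$$
which we may assume nonempty. A staircase with these indices gives
$|m_j-m_{j-1}|\le\eta$ for $j=2,\dots,N$.

The function $m_j$ does not depend on $\xi_{s_i}$ for $i>j$, and it increases
in $\xi_{s_j}$ with slope at least $\kappa$. So the $j$-th inequality does not
involve $\xi_{s_i}$ for $i>j$. Once the remaining variables are fixed, it
confines $\xi_{s_j}$ to an interval of length $2\eta/\kappa$. Integrate in
$\xi_{s_N},\dots,\xi_{s_2}$, in this order, and sum over the choices of
indices.
\end{proof}

\begin{Lem}\label{hitting}
Assume that $\max_so_s\ge\kappa$ on $\cC$, and that there is no staircase of
length $N$. Then there is a set of at most $N-1$ indices such that each
$\eta$-minimizer has $o_s>0$ for one of them.
\end{Lem}

\begin{proof}
Otherwise we can choose, $N$ times in a row, an $\eta$-minimizer on which the
previously chosen functions $o_s$ vanish, and an index with $o_s\ge\kappa$ on
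it. In reverse order, these choices form a staircase.
\end{proof}

We also need a fact about subshifts, based on the notion of synchronizing word
\cite{BH}. The \emph{splice} of $\sigma,\sigma'\in\{0,1\}^\Z$ is the sequence
equal to $\sigma_j$ for $j\le0$ and to $\sigma'_j$ for $j\ge1$. A subshift is
\emph{irreducible} if any two of its words occur, one after the other, in a
third.

\begin{Lem}\label{subshift}
Let $\Sigma\subset\{0,1\}^\Z$ be an irreducible subshift. Assume that $\Sigma$
is a finite union of compact sets $\Sigma_i$, and that the splice of two
elements of the same $\Sigma_i$ always belongs to $\Sigma$. Then periodic
points are dense in $\Sigma$.
\end{Lem}

\begin{proof}
One of the $\Sigma_i$ has interior in $\Sigma$. It therefore contains all the
elements of $\Sigma$ showing a certain word $w$ of $\Sigma$ on an interval
$[-l,l]$. By splicing, if $vw$ and $wv'$ are words of $\Sigma$, then so is
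$vwv'$. By irreducibility, any word of $\Sigma$ occurs in a word of the form
$wvw$. All the words $(wv)^kw$ are then words of $\Sigma$, and so the periodic
sequence $(wv)^\infty$ belongs to $\Sigma$.
\end{proof}

\section{Application to Lagrangian dynamics}

\subsection{Setting}

Fix a Riemannian metric on $M$ and lift it to all covers. Let $\alpha$ be
Mather's function, which is convex and superlinear. For a class $c$, the
\emph{action} of a curve is
$$
A(\ga)=\int\big(L(t,\ga,\dot\ga)-\la_c(\dot\ga)+\alpha(c)\big)\,dt .
$$
We work on the spaces $X=\Z/q\Z\times M'$, where $q\ge1$ and $M'$ is a
connected finite cover of $M$. Let $P:X\to M$ be the projection and $D$ its
degree. The positions of a curve of $M'$ at integer times are viewed in $X$,
the first coordinate increasing by one at each step.

Let $h^n(x,y)$ be the least action of a curve going from $x$ to $y$ in time
$n$. It equals $+\infty$ if the first coordinates do not match. Put $h=h^1$ and
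$h^\infty=\liminf h^n$. We write $h_M^n$ for these functions when $X=M$.
A \emph{backward solution} $u^-$ and a \emph{forward solution} $u^+$ are
continuous functions on $X$ satisfying
$$
u^-(y)=\min_x\,[u^-(x)+h(x,y)],\qquad u^+(x)=\min_y\,[h(x,y)+u^+(y)].
$$
We use the following standard facts; see \cite{Mat93} and the first part of
\cite{B}, applied to the lift of $L$ to $M'$ regarded as $q$-periodic.

\begin{itemize}
\item[(W1)] Minimizing curves are orbits and have bounded speed. Where finite,
the functions $h^n$ are uniformly bounded and uniformly semiconcave. If a
minimizing curve from $x$ to $y$ has end momenta $\pi_0,\pi_1$, then
$(\la_c-\pi_0,\pi_1-\la_c)$ is a superdifferential of $h^n$ at $(x,y)$.

\item[(W2)] The function $h^\infty$ is the uniform limit of
$\min_{n_0\le n\le n_1}h^n$ as $n_1\to\infty$ and then $n_0\to\infty$. The
functions $h^\infty(x,\cdot)$ are backward solutions, and the functions
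$h^\infty(\cdot,y)$ are forward solutions. Backward solutions form a compact
set modulo constants.

\item[(W3)] The set $\cA=\{x:h^\infty(x,x)=0\}$ is the preimage under $P$ of
the slice $t=0$ of $\cA(c)$. The flow induces a homeomorphism $f$ of $\cA$. The
\emph{static classes} are the classes of the relation
$h^\infty(a,a')+h^\infty(a',a)=0$ on $\cA$. They are compact and invariant. If
$x$ or $y$ is in $\cA$, then $h^\infty(x,y)=\inf_nh^n(x,y)$.

\item[(W4)] A backward solution satisfies
$u=\min_{a\in\cA}[u(a)+h^\infty(a,\cdot)]$, and the bracket depends only on the
static class of $a$. At $a\in\cA$ the function $u$ is differentiable,
$\la_c+du(a)$ is the momentum of the Aubry orbit, and
$u(f(a))=u(a)+h(a,f(a))$. The Aubry orbit is the only minimizing curve from $a$
to $f(a)$.
\end{itemize}

At a local minimum of a sum of semiconcave functions, all the terms are
differentiable. So, by (W1), minimizing arcs fit together into an orbit at such
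a point. In particular:
\begin{equation}\label{next}
\text{if $a\in\cA$ is a local minimizer of $u+h(\cdot,y)$, then $y=f(a)$.}
\end{equation}

For a given $X$, the speed bound in (W1) is uniform for $L-V$ and $c$ when $c$
is bounded and $V$ is $C^2$-close to a given $V_0$. Indeed, a minimizing arc is
slow at some time, and the flow of $L-V_0$ is complete. The Lipschitz constants
of $h$ and of the solutions, and the oscillations of the solutions, are then
uniform as well.

Given solutions $u^\pm$ and $m\ge0$, define on $X^{m+1}$
$$
F(z)=u^-(z_0)+\sum_{i=0}^{m-1}h(z_i,z_{i+1})+u^+(z_m).
$$
If $F(z)$ is finite, we can extend $z$ to a sequence indexed by $\Z$, by
choosing successive minimizers in the equations of $u^-$ and $u^+$. Joining its
terms by minimizing arcs gives a curve, which we call a \emph{prolongation} of
$z$. A \emph{box} is a product $Q=Q_0\times\dots\times Q_m$ of closed balls
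from a fixed countable basis of $X$, lying in consecutive components.

\subsection{Tame Lagrangians}

We say that $L$ is \emph{tame} if the following holds for all $X$ and all $c$.
\begin{itemize}
\item[(T1)] The set $\cA$ does not contain infinitely many disjoint nonempty
compact invariant sets. In particular, there are finitely many static classes.
\item[(T2)] For all solutions $u^\pm$ and each box $Q$, the set
$$
\{z_0\;:\;z\text{ minimizes }F|_Q\}\setminus\cA
$$
contains no nontrivial continuum.
\end{itemize}

\begin{Prop}\label{tame}
Tameness is generic in the sense of Ma\~n\'e.
\end{Prop}

\begin{proof}
Put $d=\dim M$ and $b=\dim H^1(M,\R)$. By \cite[Corollary 2]{BC}, generically
every class has at most $b+1$ ergodic minimizing measures. Then $\cA(c)$ has at
most $b+1$ minimal subsets. Each of them is the image of at most $D$ minimal
subsets of $\cA$. This gives (T1).

For (T2), fix $X$, a box $Q$, an open ball $O$ from a countable basis of $M$,
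and an integer $k$. Let $\cB$ be the set of potentials $V$ with the following
property. For some $|c|\le k$ and some solutions $u^\pm$ of $L-V$, there is a
continuum $\Gamma\subset X$ such that
\begin{itemize}
\item $\diam P(\Gamma)\ge1/k$ and $\dist(P(\Gamma),M\setminus O)\ge1/k$;
\item each $x\in\Gamma$ equals $\ga_x(0)$, where $\ga_x$ prolongs a minimizer
of $F|_Q$ and $P\ga_x(t)\in O$ for at most $k$ integers $t$.
\end{itemize}

If (T2) fails for $L-V$, then $V$ lies in one of these countably many sets. To
see this, take a point $x\notin\cA$ of the offending continuum. Then
$\inf_nh_M^n(Px,Px)>0$, since otherwise repeating loops would put $x$ in $\cA$.
So the $h_M^n$ have a common positive lower bound on $O\times O$, for a small
ball $O$ around $Px$. The action of a prolongation between two integer times is
bounded above, uniformly over the minimizers. Hence the number of its visits to
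$O$ is bounded. Take for $\Gamma$ a small subcontinuum containing $x$.

It remains to prove that $\cB$ is nowhere dense. Fix $V_0$, $r\ge2$, and an
open $C^r$-neighborhood $\cU$ of $V_0$ on which the bounds of the previous
subsection are uniform for $|c|\le k$. Let $R$ be the speed bound and put
$R'=2+4R$. Below, $C$ denotes constants independent of the small parameters
$\delta$ and $\rho$.

\smallskip
\emph{The perturbation.} Choose a $\delta$-dense set $J_\delta\subset M$ with
at most $C\delta^{-d}$ points. For $s\in J_\delta$, take a smooth function
$\beta^\delta_s:\T\times M\to[0,1]$ with
$\|\beta^\delta_s\|_{C^r}\le C\delta^{-r}$. We require it to equal $1$ where
$|t|\le\delta$ and $\dist(x,s)\le(1+R)\delta$, and to vanish outside the region
with these bounds doubled.

For an $R$-Lipschitz curve defined between two distinct integer times, let
$o^\delta_s(\ga)$ be the integral of $\beta_s^\delta$ along it. Each integer
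time at which the curve is $\delta$-close to $s$ contributes at least $\delta$
to $o^\delta_s$. Conversely, if $o^\delta_s(\ga)>0$, then the curve is
$R'\delta$-close to $s$ at some integer time. Set
$$
V_*=V_0-\sum_{s\in J_\delta}\xi_s\beta_s^\delta
        -\sum_{s\in J_\rho}\zeta_s\beta_s^\rho ,
$$
with independent uniform coefficients $\xi_s\in[0,\delta^{r+d+1}]$ and
$\zeta_s\in[0,\delta^{1/2}]$. Define
\begin{gather*}
K=1+d(b+2)+(b+1)(r+2d+2),\qquad T=\lceil\delta^{-K}\rceil,\\
K'=(K+1)(b+1)+2d,\qquad N=2K'+2,\qquad \nu=kND^2(b+1)^2 .
\end{gather*}
Fix a small $\rho$ with $(R'+1)\rho<1/(2k\nu)$, and let $\delta\to0$. Then
$V_*\in\cU$. We show that, with probability tending to one, no $V\in\cU$ with
$\|V-V_*\|_{C^0}<\delta/T$ belongs to $\cB$.

\smallskip
\emph{First event.} Freeze $\zeta$. Let $c_*$ range over a $1/T$-dense subset
of $\{|c|\le k\}$ with at most $CT^b$ points. Apply Theorem \ref{isolation} to
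the $R$-Lipschitz curves $[0,T]\to M$, with $a_\xi=\int(L-V_*-\la_{c_*})$ and
$\kappa=\delta T/|J_\delta|$. Take for $\eta$ a large constant. The probability
that some $c_*$ has a staircase of length $b+2$ is at most
$$
CT^b\,\delta^{-d(b+2)}\big(T^{-1}\delta^{-(r+2d+2)}\big)^{b+1}\le C\delta .
$$
Assume that there is none. Consider $V$ as above, $|c|\le k$, and a
prolongation for $L-V$ and $c$. Its pieces on $[-T,0]$ and on $[m+1,m+1+T]$
have action at most $C$, whereas every curve between integer times has action
at least $-C$. Passing from $(c,V)$ to the nearest $(c_*,V_*)$ changes the
integrals by at most $C$. So the projections of these pieces, translated in
time, are $\eta$-minimizers.

By the pigeonhole principle $\max_so^\delta_s\ge\kappa$ on all our curves, so
Lemma \ref{hitting} applies. It gives at most $D(b+1)$ points of
$P^{-1}(J_\delta)$, which we call \emph{hubs} and which depend only on $c_*$.
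Each of the two pieces passes $R'\delta$-close to a hub at an integer time.

\smallskip
\emph{Second event.} Now freeze $\xi$. Let $(c_*,\alpha_*)$ range over a
$\delta/T$-dense subset of a bounded set containing all the relevant pairs
$(c,\alpha(c))$. Let $y,y'$ range over $P^{-1}(J_\delta)$. This makes at most
$C\delta^{-K'}$ choices.

For each choice, let $\cC$ be the set of $R$-Lipschitz curves defined on an
interval $[t,t']$ with integer ends $t\in[-T,0]$ and $t'\in[m+1,m+1+T]$, such
that
$$
(\ga(0),\dots,\ga(m))\in Q,\qquad
\dist(\ga(t),y)\le R'\delta,\qquad \dist(\ga(t'),y')\le R'\delta .
$$
Apply Theorem \ref{isolation} to the variables $\zeta$, with
$a_\zeta=\int(L-V_*-\la_{c_*}+\alpha_*)$ and $\kappa=\rho$. Take for $\eta$ a
large constant times $\delta$. The probability that some choice has a staircase
of length $N$ is at most
$$
C\delta^{-K'}|J_\rho|^N\big(C\delta^{1/2}/\rho\big)^{N-1},
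$$
which tends to zero with $\delta$. Assume that there is none.

\smallskip
\emph{Conclusion.} Suppose that $V\in\cB$. The continuum $\Gamma$ contains
$\nu$ points whose projections are mutually $1/(k\nu)$ apart. For $kN$ of these
points $x$, the curves $\ga_x$ pass near the same hub $y$ in the past and near
the same hub $y'$ in the future. Cut them there, to obtain elements of $\cC$.

For $L-V$ and $c$, every element of $\cC$ has action at least
$$
\min_QF-u^-(y)-u^+(y')-C\delta,
$$
and our curves attain this bound up to $C\delta$. Passing to the nearest
$(c_*,\alpha_*)$ and to $V_*$ changes all actions by at most $C\delta$. So our
curves are $\eta$-minimizers.

For each of the $kN$ points $x$, choose $s(x)\in J_\rho$ within $\rho$ of $Px$.
Then $o^\rho_{s(x)}(\ga_x)\ge\rho$. If $o^\rho_{s(x')}(\ga_x)>0$, then $P\ga_x$
is within $(R'+1)\rho$ of $Px'$ at an integer time. This is a visit to $O$, and
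it can serve only one point $x'$. So each curve has $o^\rho_{s(x')}>0$ for at
most $k$ points $x'$. We can therefore choose $x_1,\dots,x_N$ successively,
with $o^\rho_{s(x_i)}$ vanishing on all the earlier curves. This is a
staircase, a contradiction.
\end{proof}

\subsection{Wells}

From now on $L$ is tame. Choose $C_0$, depending only on $L$, such that
$$
B=\alpha(c)+C_0(1+|c|)
$$
satisfies $B\ge1$ and bounds the action of every geodesic segment of length at
most $3\diam M$ run in unit time. Then $h_M\le B$, $h_M^\infty\le2B$, and the
backward solutions on $M$ have oscillation at most $B$.

Let $u$ be a backward solution on $X$. A \emph{well} for $u$ consists of a
point $a'\in\cA$ and a local minimizer $z$ of the function $F$ associated with
$u^-=u$, $u^+=h^\infty(\cdot,a')$ and some $m\ge0$, such that
$$
z_0\notin\cA\qquad\text{and}\qquad F(z)\le u(a')+2B .
$$

For static classes $S\ni a$ and $S'\ni a'$, write $S\preceq S'$ if
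$u(a')=u(a)+h^\infty(a,a')$. This is a partial order on a finite set. Call its
minimal elements the \emph{sources} of $u$. By (W4), we have
$u=u(a)+h^\infty(a,\cdot)$ in a neighborhood of a source $S\ni a$. Finally, let
$$
\cI(a,a')=\{x\;:\;h^\infty(a,x)+h^\infty(x,a')=h^\infty(a,a')\}.
$$
This is the set of minimizers of $h^\infty(a,\cdot)+h^\infty(\cdot,a')$. By
(T2) with $m=0$, the set $\cI(a,a')\setminus\cA$ contains no nontrivial
continuum.

\begin{Prop}\label{forcing}
Assume that, for some $X$, the lift to $X$ of each backward solution on $M$ has
a well. Then all the classes near $c$ force each other. Moreover, the orbit
segments realizing the forcing can be taken with speed at least $R(c)$, where
$R(c)$ depends only on $L$ and $|c|$ and tends to infinity with $|c|$.
\end{Prop}

\begin{proof}
Fix such a lift $u$ and a well $(a',z)$ for it.

\smallskip
\emph{Isolating the well.} Choose a box $Q$ containing $z$ in its interior and
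on which $z$ minimizes $F$. Let $Z$ be the set of minimizers of $F|_Q$.

Suppose that $z'\in Z$ and $z'_0=z_0$. The arc from $z_0$ to $z_1'$ starts with
momentum $\la_c+du(z_0)$, so $z'_1=z_1$. This point is again interior, so the
next arc continues the same orbit. Inductively, $z'=z$. By compactness, the
elements of $Z$ which start close to $z_0$ are therefore interior to $Q$.

By (T2) and Lemma \ref{separation}, the point $z_0$ has arbitrarily small open
neighborhoods $U_0$ such that no element of $Z$ starts on $\partial U_0$. Take
one whose closure lies in a simply connected open set $\Omega\subset Q_0$, and
put $Q'=\overline{U_0}\times Q_1\times\dots\times Q_m$. If $U_0$ is small
enough, all the minimizers of $F|_{Q'}$ are interior to $Q'$.

\smallskip
\emph{Reaching every endpoint.} Write
$F_0(z)=u(z_0)+\sum h(z_i,z_{i+1})$, and consider the backward solution
$$
v(y)=\min_{z\in Q'}\,[F_0(z)+h^\infty(z_m,y)].
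$$
Let $\mathcal V$ be the open set of points $y$ for which all the minimizers in
this formula are interior to $Q'$. It contains $a'$. If
$v(a')=v(y)+h^\infty(y,a')$, then each minimizer for $y$ is a minimizer for
$a'$, so $y\in\mathcal V$. Hence $\mathcal V$ contains a source $S_1$ of $v$
lying below the class of $a'$. Fix $a_1\in S_1$.

Let $\cI$ be the union of the sets $\cI(a_1,a'')$, $a''\in\cA$. These sets
depend only on the static class of $a''$, so the union is finite. By Lemma
\ref{separation}, there is an open set $U_1\supset S_1$ such that
$$
\overline{U_1}\subset\mathcal V,\qquad
v=v(a_1)+h^\infty(a_1,\cdot)\ \text{ on }\overline{U_1},\qquad
\partial U_1\cap\cI=\emptyset .
$$
For $y\in X$, define on $Q'\times\overline{U_1}$
$$
\Psi_y(z,p)=F_0(z)+h^\infty(z_m,p)+h^\infty(p,y).
$$
Its minimum is $v(a_1)+h^\infty(a_1,y)$. At a minimizer we have
$h^\infty(a_1,p)+h^\infty(p,y)=h^\infty(a_1,y)$. By (W4) there is $a''\in\cA$
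with $h^\infty(p,y)=h^\infty(p,a'')+h^\infty(a'',y)$, and then
$p\in\cI(a_1,a'')$. So $p\in U_1$, and therefore $z$ is interior to $Q'$.

By compactness there is $\e\in(0,1]$ such that, for all $y$, the values of
$\Psi_y$ on the boundary of $Q'\times\overline{U_1}$ exceed its minimum by more
than $2\e$.

Note also that $v(a_1)-u(a_1)\le v(a')-u(a')\le2B$. Each point of $M$ has a
lift $y$ with $h(a_1,y)\le B$, and for this lift
\begin{equation}\label{size}
\min\Psi_y\le\min u+4B .
\end{equation}

\smallskip
\emph{Changing the class.} By (W2), finitely many solutions $u$ suffice for
their $\e/2$-neighborhoods to cover all the backward solutions on $M$, modulo
constants. Let $w$ be semiconcave on $M$. After adding a constant to $w$, the
backward solution $\min_x[w(x)+h_M^\infty(x,\cdot)]$ is $\e/2$-close to one of
these $u$.

Let $c',c''$ be close to $c$. Define $h'$ on $M$ and $h''$ on $X$ by replacing
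$\la_c$ in the action by $\la_{c'}$ and $\la_{c''}$ respectively. Let $k'$ and
$k''$ be the minima of $h'^{\,n}$ and $h''^{\,n}$ over $n_0\le n\le n_1$. Let
$g$ be the primitive of $\la_{c''}-\la_{c'}$ on $\Omega$ vanishing at a fixed
point. For $\bar y\in M$, let $w'(\bar y)$ be the minimum of
$$
w(x)+k'(x,Pz_0)-g(z_0)+\sum h''(z_i,z_{i+1})+k''(z_m,p)+k''(p,y)
$$
over $x\in M$, $(z,p)\in Q'\times\overline{U_1}$ and $y\in P^{-1}(\bar y)$.

Choose $n_0\ge12$ and $n_1$ by (W2), and then $c',c''$ close enough to $c$,
independently of $w$. After minimization in $x$, the expression above is then
$\e$-close to $\Psi_y(z,p)$. So at every minimizer the pair $(z,p)$ is
interior, and the corresponding arcs fit together into an orbit $\ga$. At $z_0$
the term $-g$ compensates for the change of closed form.

The orbit $\ga$ starts on $\cG(c',w)$ and lasts at most $3n_1+m$ units of time.
The function $w'$ is semiconcave. Where it is differentiable, $\ga$ ends with
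momentum $\la_{c''}+dw'(\bar y)$. Limits of minimizers are minimizers, so every
point of the closure of $\cG(c'',w')$ is reached in this way. Thus $c'$ forces
$c''$.

\smallskip
\emph{Speed.} If $c',c''$ are close enough to $c$, then
$A(\ga)\le w'(\bar y)-w(x)+1$. We also have $\min u\le w(x)+2B+1$. With
\eqref{size} this gives $A(\ga)\le6B+3\le9B$. Every piece of $\ga$ between
integer times has action at least $-B$. Hence every such piece has action at
most $11B$.

Suppose that the speed of $\ga$ is less than $R$ at some time. By completeness
it is bounded, in terms of $L$ and $R$, on a piece of length $12$. That piece
has action at least $12\alpha(c)-C(1+|c|)$, where $C=C(L,R)$. So
$\alpha(c)\le(C+11C_0)(1+|c|)$, which is false for large $|c|$.
\end{proof}

\begin{Lem}\label{two}
If $X$ has at least two static classes, then the lift $u$ of any backward
solution on $M$ has a well.
\end{Lem}

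\begin{proof}
Let $S$ be a source of $u$. The set $\cA$ is a union of fibers of $P$ and $M'$
is connected. So any two points of $\cA$ are joined by a chain in $\cA$ whose
steps satisfy $h\le B$. Hence there are $a\in S$ and $a'\in\cA\setminus S$ with
$h^\infty(a,a')\le B$.

Let $W$ be an open neighborhood of $S$ such that $\overline W\cap\cA=S$ and
$u=u(a)+h^\infty(a,\cdot)$ near $\overline W$. Take chains from $a$ to $a'$
whose actions tend to $h^\infty(a,a')$, and consider the first step which
leaves $W$. By (W3), in the limit we get $x\in\overline W$ and $y\notin W$ with
$$
h^\infty(a,x)+h(x,y)+h^\infty(y,a')=h^\infty(a,a').
$$
Thus $x\in\cI(a,a')$, and $x$ minimizes $h^\infty(a,\cdot)+h(\cdot,y)$. If $x$
were in $S$, then \eqref{next} would give $y=f(x)\in S$. So $x\notin\cA$. It is
a local minimizer of $u+h^\infty(\cdot,a')$, with value
$u(a)+h^\infty(a,a')\le u(a')+2B$.
\end{proof}

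\subsection{Itineraries}

The next proposition is the heart of the matter.

\begin{Prop}\label{solid}
Assume that every $X$ has a single static class, and that no backward solution
on any $X$ has a well. Then $\cA(c)$ is solid.
\end{Prop}

\begin{proof}
On a given $X$, fix $a\in\cA$ and take $u^-=h^\infty(a,\cdot)$ and
$u^+=h^\infty(\cdot,a)$. The sum $u^-+u^+$ is nonnegative and vanishes exactly
on $\cA$. The value of $F$ on a block of a sequence does not decrease when the
block is enlarged. For $z\in X^\Z$ put
$$
E(z)=\sup_nF(z_{-n},\dots,z_n)\ge0,\qquad \cE_\theta=\{E\le\theta\}.
$$
The function $E$ is lower semicontinuous and invariant under time shifts. Each
finite block extends to a sequence with $E=F$. By \eqref{next}, the set $\cE_0$
consists of the orbits of $f$. By compactness, when $\theta$ is small, all the
blocks of a given length in $\cE_\theta$ are uniformly close to pieces of
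orbits.

Since there is one static class, $u^-(x)+h^\infty(x,x')+u^+(x')=0$ for
$x,x'\in\cA$. Therefore:
\begin{itemize}
\item[$(*)$] For $x,x'\in\cA$ and $\theta>0$, there is a sequence with
$E<\theta$ which follows an orbit up to $x$, and later follows an orbit from
$x'$ on.
\end{itemize}
For small $\theta$, such a sequence cannot pass from one part to the other of a
partition of $\cA$ into two compact invariant sets. So there is no such
partition. Every connected finite cover of $\T\times M$ is covered by some
$\R/q\Z\times M'$. We conclude:
\begin{itemize}
\item[$(**)$] The preimage of $\cA(c)$ in every connected finite cover of
$\T\times M$ is connected.
\end{itemize}

Now suppose that the preimage of $\cA(c)$ in a transverse cover $\hat Y$ of
$\T\times M'$ is disconnected. Take $X=M'$, and let $\hat X\subset\hat Y$ be the
preimage of $\{0\}\times M'$. The preimage $\hat\cA\subset\hat X$ of $\cA$
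carries a lift $\hat f$ of $f$. It is the disjoint union of two nonempty closed
$\hat f$-invariant sets $\hat\cA^0$ and $\hat\cA^1$. Choose disjoint open
neighborhoods $O^0,O^1$ of these sets.

\smallskip
\emph{The coding.} Take $\theta\le1$ small. By (W4), the minimizing arcs
joining consecutive terms of a sequence of $\cE_\theta$ are uniformly close to
Aubry arcs. So these sequences lift continuously to $\hat X$, once the lift of
one term is chosen. Let $\hat\cE_\theta$ be the space of lifted sequences. There
is $\ell\ge1$ such that $\chi$ varies by at most $\ell$ at each step.

By transversality and compactness, there is $n_*$ such that
$\chi\circ\hat f^{\,n_*}\ge\chi+2$ on $\hat\cA$. For small $\theta$ this gives
$\chi(z_{n+n_*})\ge\chi(z_n)+1$ on $\hat\cE_\theta$. Hence each
$z\in\hat\cE_\theta$ has a term with $|\chi|\le\ell$, and its terms with
$|\chi|\le3\ell$ lie in a block of bounded length. Reducing $\theta$, this block
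is so close to a piece of orbit that it lies in a single $O^i$. Put
$$
\sigma_0(z)=i,\qquad \sigma_j(z)=\sigma_0(\tau^{-j}z).
$$
The symbol $\sigma_j(z)$ can be read from any term of $z$ with
$|\chi-j|\le3\ell$. It is locally constant in $z$ and invariant under time
shifts. We call $(\sigma_j(z))_{j\in\Z}$ the \emph{itinerary} of $z$.

Let $\Sigma$ be the set of itineraries of the orbits of $\hat f$. Each orbit
meets the compact set $\hat\cA_\ell=\hat\cA\cap\{|\chi|\le\ell\}$. So $\Sigma$
is a subshift, and both symbols occur in it.

\smallskip
\emph{If $E(z)<\theta$, then the itinerary of $z$ belongs to $\Sigma$.} Fix a
finite part of this itinerary, and let $\cW\subset\hat\cE_\theta$ be the set of
sequences having the same symbols at these places. It is open, closed and
invariant under time shifts. Each of its elements has a shift in the compact
set $\cW\cap\{|\chi(z_0)|\le\ell\}$. So $E$ attains its minimum on $\cW$ at
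some $z'$, and $E(z')<\theta$.

For large $n$, the block $(z'_{-n},\dots,z'_n)$ is a local minimizer of $F$.
Indeed, a nearby block with a smaller value of $F$ would extend to an element
of $\cW$ with $E<E(z')$. Since there is no well, $z'_{-n}\in\cA$. By
\eqref{next} and (W1), the block is then a piece of an orbit of $f$. So $z'$ is
an orbit, and the given word occurs in $\Sigma$.

\smallskip
\emph{The subshift is a periodic orbit.} Take two words of $\Sigma$ and orbits
showing them. Apply $(*)$ with $x$ far enough along the first orbit and $x'$
far enough back along the second. The resulting itinerary shows the two words
in order. So $\Sigma$ is irreducible.

Next, let $x,x'\in\hat\cA_\ell$ be close to each other. Define
$z_n=\hat f^{\,n}(x)$ for $n\le0$ and $z_n=\hat f^{\,n}(x')$ for $n\ge1$. Then
$E(z)\le C\dist(x,x')<\theta$. The symbols $\sigma_j(z)$ can be read at times
$n\le0$ when $j\le0$, and at times $n\ge1$ when $j\ge1$. So the splice of the
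itineraries of $x$ and $x'$ belongs to $\Sigma$. Covering $\hat\cA_\ell$ by
finitely many small compact sets, we can apply Lemma \ref{subshift}. Periodic
points are therefore dense in $\Sigma$.

Distinct periodic orbits of $\Sigma$ determine disjoint nonempty compact
invariant subsets of $\cA$. By (T1), $\Sigma$ is finite. Being irreducible, it
is a single periodic orbit. Its period $p$ is at least $2$, since both symbols
occur.

The itinerary now divides $\hat\cA$ into $p$ nonempty closed sets, each
invariant under $\hat f$ and $\tau^p$. So the preimage of $\cA(c)$ in the
connected finite cover $\hat Y/\tau^p$ is disconnected. This contradicts
$(**)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
By Proposition \ref{tame} we may assume that the Lagrangian is tame. Let
$\cA(c)$ be non-solid. If some $X$ has two or more static classes, then Lemma
\ref{two} gives the hypothesis of Proposition \ref{forcing}. Otherwise,
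Proposition \ref{solid} gives a well on some $X$. The backward solution on this
$X$ is unique up to a constant, by (W4). So the hypothesis of Proposition
\ref{forcing} holds again. \qed

\section{Escaping orbits}

\noindent{\bf Proof of Corollary \ref{orbits}.}
By Theorem \ref{main} and connectedness, all the classes of $C$ force each
other. Bernard proves in \cite{B} that mutually forcing classes have the
heteroclinic and visiting orbits described in (i).

For (ii), cover the path by the neighborhoods of Proposition \ref{forcing}. We
get classes $c_j\to\infty$, pseudographs $\cG_j$ of class $c_j$, integers
$N_j$, and numbers $R_j\to\infty$ with the following property. Each point of
$\overline{\cG_{j+1}}$ is the end of an orbit segment which starts on $\cG_j$,
lasts between $1$ and $N_j$ units of time, and has speed at least $R_j$.

Going backwards from $\cG_j$, we obtain for each $j$ an orbit made of the first
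$j$ such segments. It starts in the compact set $\overline{\cG_0}$. By a
diagonal argument we may assume that the starting points converge and that the
duration of each segment stabilizes. The speed of the limit orbit tends to
infinity. \qed

\medskip

\noindent{\bf Proof of Corollary \ref{groups}.}
Let $L$ be tame, and let $c=se$ with $s>0$ so large that $\alpha(c)>\alpha(0)$.
By Corollary \ref{orbits}, it is enough to prove that $\cA(c)$ is not solid.

Along an orbit of $\cA(c)$ the action for the class $c$ is bounded, and the
action for the class $0$ is bounded below. Hence, for $t\le t'$,
\begin{equation}\label{drift}
s\int_t^{t'}\la_e(\dot\ga)\ge(\alpha(c)-\alpha(0))(t'-t)-C .
\end{equation}
Let $\psi:\pi_1(M')\to G$ be the given epimorphism. Let $\hat M\to M'$ be the
connected infinite cyclic cover associated with $e$, and let $\tau$ be its deck
generator. By \eqref{drift}, the cover $\T\times\hat M$ is transverse to
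$\cA(c)$.

\smallskip
\emph{The free group.} Choose a basis of $F_2$ in which $e$ is a positive
multiple of the exponent sum of the first generator. Realize $\psi$ by a map
from $M'$ to a figure eight. Then $\hat M$ maps to the graph formed by the real
line with a loop attached at each integer. Take for $\chi$ the position along
the line. By \eqref{drift}, each lifted orbit meets $\{\chi=0\}$. Moreover there
is an integer $l\ge1$ such that, between two such meetings, it stays in
$\{|\chi|<l\}$.

Let $\hat M_2\to\hat M$ be the double cover given by the parity of the total
number of turns around the loops placed at the odd multiples of $l$. It is
connected because $\psi$ is onto. The map $\tau^{2l}$ lifts to it, and the
quotient is a finite cover of $M$. So $\T\times\hat M_2$ is a transverse cover.

Over $\{|\chi|<l\}$, the double cover consists of two disjoint sheets. Each
lifted orbit meets $\{\chi=0\}$ in exactly one of them. The time needed to reach
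this level is locally bounded, by \eqref{drift}. So the orbits using a given
sheet form a closed set, and both sheets are used. Hence $\cA(c)$ is not solid.

\smallskip
\emph{The solvable group.} We use a shadowing argument in the manner of Franks
\cite{Franks}. Realize $\psi$ by a smooth map from $M'$ to the mapping torus of
$\Lambda$. Replacing $\Lambda$ by its inverse if needed, we get a map
$(\xi,\chi):\hat M\to\T^2\times\R$ with $\xi\circ\tau=\Lambda\xi$ and
$\chi\circ\tau=\chi+1$.

Let $\mu>1$ be the spectral radius of $\Lambda$. Along a lifted orbit of
$\cA(c)$, lift $\xi$ to $\R^2$ and let $\xi_u,\xi_s$ be its unstable and stable
coordinates. Then $|\dot\xi_u|\le C\mu^{\chi}$ and
$|\dot\xi_s|\le C\mu^{-\chi}$. By \eqref{drift}, the formula
$$
\Xi=\big(\xi_u(-\infty),\,\xi_s(+\infty)\big)\mod\Z^2
$$
defines a continuous map from the preimage of $\cA(c)$ to $\T^2$. It is
constant on orbits, and $\Xi\circ\tau=\Lambda\Xi$. Its image $Z$ is
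$\Lambda$-invariant. It is compact, since every orbit meets $\{\chi=0\}$.

Suppose that $\cA(c)$ is solid. Repeat the construction on the finite cover
given by the subgroup $(2\Z)^2\rtimes\Z$ of $G$. It shows that the full preimage
of $Z$ in $\R^2/(2\Z)^2$ is connected. So $Z$ is a nontrivial continuum.

A small nontrivial subcontinuum of $Z$ has a nontrivial projection to one of the
eigendirections of $\Lambda$. Its forward or backward iterates approach longer
and longer segments of irrational slope. Therefore $Z=\T^2$. The periodic orbits
of $\Lambda$ then pull back to infinitely many disjoint nonempty compact
invariant subsets of $\cA\subset M'$. This contradicts (T1). \qed

\medskip

To apply the corollary to a surface of negative Euler characteristic, take any
$e\ne0$ and pass to an orientable finite cover. There $e$ is a multiple of the
intersection number with a simple closed curve. Choose a second such curve,
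disjoint from the first, so that their union does not separate. The pair defines
the required epimorphism onto $F_2$.

\appendix
\section{Continua}

We recall two standard facts \cite[Chapter V]{Nadler}. First, each point of a
nontrivial continuum lies in arbitrarily small nontrivial subcontinua. Second,
suppose that no continuum of a compact metric space meets both of two given
closed subsets. Then the space is the disjoint union of two compact sets, one
containing each of these subsets.

\begin{Lem}\label{separation}
Let $Z=Z_1\cup\dots\cup Z_l$ be a union of compact subsets of $X$. Let
$S\subset Z$ be compact, and let $W$ be a compact neighborhood of $S$. Assume
that none of the sets $(Z_i\cap W)\setminus S$ contains a nontrivial continuum.
Then there is an open set $U$ with $S\subset U\subset W$ and
$\partial U\cap Z=\emptyset$.
\end{Lem}

\begin{proof}
Suppose that a continuum in $Z\cap W$ meets both $S$ and $\partial W$. By the
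first fact, it contains a nontrivial continuum disjoint from $S$. Some $Z_i$ has
interior in the latter, and so contains a nontrivial subcontinuum of it. This is
excluded.

By the second fact, $Z\cap W$ is the disjoint union of two compact sets, one
containing $S$ and the other containing $Z\cap\partial W$. Take for $U$ a small
neighborhood of the first.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} P. Bernard, \emph{The dynamics of pseudographs in convex
Hamiltonian systems}, J. Amer. Math. Soc. 21 (2008), 615--669.

\bibitem{BC} P. Bernard and G. Contreras, \emph{A generic property of families
of Lagrangian systems}, Ann. of Math. 167 (2008), 1099--1108.

\bibitem{BKZ} P. Bernard, V. Kaloshin and K. Zhang, \emph{Arnold diffusion in
arbitrary degrees of freedom and normally hyperbolic invariant cylinders}, Acta
Math. 217 (2016), 1--79.

\bibitem{BH} F. Blanchard and G. Hansel, \emph{Syst\`emes cod\'es}, Theoret.
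Comput. Sci. 44 (1986), 17--49.

\bibitem{BT} S. Bolotin and D. Treschev, \emph{Unbounded growth of energy in
nonautonomous Hamiltonian systems}, Nonlinearity 12 (1999), 365--388.

\bibitem{CX} C.-Q. Cheng and J. Xue, \emph{Arnold diffusion in nearly
integrable Hamiltonian systems of arbitrary degrees of freedom},
arXiv:1503.04153.

\bibitem{CY} C.-Q. Cheng and J. Yan, \emph{Existence of diffusion orbits in a
priori unstable Hamiltonian systems}, J. Differential Geom. 67 (2004),
457--517.

\bibitem{CP} G. Contreras and G. Paternain, \emph{Connecting orbits between
static classes for generic Lagrangian systems}, Topology 41 (2002), 645--666.

\bibitem{DLS} A. Delshams, R. de la Llave and T. M. Seara, \emph{A geometric
approach to the existence of orbits with unbounded energy in generic periodic
perturbations by a potential of generic geodesic flows of $\T^2$}, Comm. Math.
Phys. 209 (2000), 353--392.

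\bibitem{Du} J. Du, \emph{Generic linear momentum escape for twist maps},
arXiv:2611.00254.

\bibitem{Fathi} A. Fathi, \emph{Orbites h\'et\'eroclines et ensemble de
Peierls}, C. R. Acad. Sci. Paris S\'er. I Math. 326 (1998), 1213--1216.

\bibitem{Franks} J. Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure
Math. 14 (1970), 61--93.

\bibitem{GT} V. Gelfreich and D. Turaev, \emph{Unbounded energy growth in
Hamiltonian systems with a slowly varying parameter}, Comm. Math. Phys. 283
(2008), 769--794.

\bibitem{Gu} A. Gulkanov, \emph{The Arnold diffusion conjecture for generic
analytic Hamiltonian systems with three or more degrees of freedom},
arXiv:2612.36634.

\bibitem{KZ} V. Kaloshin and K. Zhang, \emph{Arnold diffusion for smooth
systems of two and a half degrees of freedom}, Ann. of Math. Studies 208,
Princeton University Press, 2020.

\bibitem{Mane} R. Ma\~n\'e, \emph{Generic properties and problems of minimizing
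measures of Lagrangian systems}, Nonlinearity 9 (1996), 273--310.

\bibitem{Mat91} J. Mather, \emph{Action minimizing invariant measures for
positive definite Lagrangian systems}, Math. Z. 207 (1991), 169--207.

\bibitem{Mat93} J. Mather, \emph{Variational construction of connecting
orbits}, Ann. Inst. Fourier 43 (1993), 1349--1386.

\bibitem{MVV} K. Mulmuley, U. Vazirani and V. Vazirani, \emph{Matching is as
easy as matrix inversion}, Combinatorica 7 (1987), 105--113.

\bibitem{Nadler} S. Nadler, \emph{Continuum theory: an introduction}, Marcel
Dekker, 1992.

\end{thebibliography}

\end{document}
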